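\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tr}{{}^t\!}
\newcommand{\QH}{\widetilde{QH}}

\begin{document}

\title[Quasi-homomorphisms and lengths of powers]{Quasi-homomorphisms and lengths of powers in elementary linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every commutative ring $A$ and every $n\geq 3$, all quasi-homomorphisms on $EL_n(A)$ are bounded. In fact, the powers of any fixed element are products of a bounded number of elementary matrices, so the commutator length is bounded on each cyclic subgroup. This settles the question of Ab\'ert and Monod on $SL_n(\mathbb{C}[x])$ for all $n\geq 3$, and shows that universal lattices have property (TT). Commutativity cannot be omitted: for every $n\geq 3$, the space of homogeneous quasi-homomorphisms on $EL_n(\Z\langle x,y\rangle)$ is infinite dimensional.
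\end{abstract}

\maketitle

\section{\textbf{Introduction and main results}}\label{sec:intro}

All groups in this paper are discrete unless stated otherwise, and all rings are associative and unital. The letter $A$ stands for a commutative ring, $B$ for an arbitrary ring, and $D$ for a division ring. For $i\neq j$, the \textit{elementary matrix} $e_{ij}(b)$ differs from the identity only in having $b$ as its $(i,j)$-th entry. The elementary matrices generate the \textit{elementary linear group} $EL_n(B)$. Together with the invertible diagonal matrices they generate $GE_n(B)$. We write $\tr g$ for the transpose of $g$, and we embed $GL_2$ in $GL_n$ as the upper left block.

A function $\psi\colon\Gamma\to\R$ on a group is a \textit{quasi-homomorphism} if its \textit{defect}
$$
\Delta(\psi)=\sup_{g,h\in\Gamma}|\psi(gh)-\psi(g)-\psi(h)|
$$
is finite. Let $\QH(\Gamma)$ be the space of quasi-homomorphisms modulo sums of homomorphisms and bounded functions. It is the kernel of the comparison map $H^2_b(\Gamma;\R)\to H^2(\Gamma;\R)$ from bounded to ordinary cohomology. We shall study it by means of the following lengths.

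\begin{defn}
\begin{itemize}
\item For $g\in[\Gamma,\Gamma]$, the \textit{commutator length} $\mathrm{cl}(g)$ is the minimal number of factors in an expression of $g$ as a product of commutators. The \textit{stable commutator length} is $\mathrm{scl}(g)=\lim_{k\to\infty}\mathrm{cl}(g^k)/k$.
\item For $g\in EL_n(B)$, the \textit{elementary length} $\ell(g)$ is the minimal number of factors in an expression of $g$ as a product of elementary matrices.
\end{itemize}
\end{defn}

By C.~Bavard's duality theorem \cite{Bav}, $\QH(\Gamma)=0$ if and only if scl is zero on $[\Gamma,\Gamma]$. M.~Burger and N.~Monod \cite{BM} proved this vanishing for higher rank lattices. If $F$ is a field of infinite transcendence degree over its prime field, then $\ell$ and cl are unbounded on $SL_n(F[x])$, by W.~van der Kallen \cite{Kal} and R.~K.~Dennis and L.~N.~Vaserstein \cite{DV}. M.~Ab\'ert and Monod \cite[Problem Q]{Mon} asked whether these groups have non-trivial quasi-homomorphisms.

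M.~Mimura \cite{Mim1} showed that they have none when $n\geq 6$. His theorem applies to $EL_n(A)$ under three hypotheses: $n\geq 6$; $EL_2(A)=SL_2(A)$; and $EL_n(A)$ is boundedly generated by $SL_2(A)$ and commutators. The last two hold for euclidean rings. The second fails for $\Z[x]$, and the case of the \textit{universal lattices} $SL_n(\Z[x_1,\ldots,x_m])$, $n\geq 3$, was left open in \cite{Mim1} and posed as a question in \cite[Subsection 2.2]{Mim2}. More recently, T.~Kastenholz and R.~J.~Sroka \cite{KS} proved stability for the bounded cohomology of $GL_n(B)$, when $n$ is large compared with the stable rank of $B$.

Our main result removes both hypotheses on the ring and covers every $n\geq 3$.

\begin{thm}[Main Theorem]\label{thm:main}
Let $A$ be any commutative ring and let $n\geq 3$.
\begin{itemize}
\item[$(1)$] Every quasi-homomorphism on $EL_n(A)$ is bounded.
\item[$(2)$] The commutator length, and more generally every conjugation-invariant norm on $EL_n(A)$, is bounded on each cyclic subgroup.
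\item[$(3)$] We have $\QH(\Gamma)=0$ for every group $\Gamma$ with $EL_n(A)\leq\Gamma\leq GL_n(A)$, in particular for $SL_n(A)$.
\end{itemize}
\end{thm}

The range of $n$ is optimal, because $EL_2(\Z)=SL_2(\Z)$ has unbounded quasi-homomorphisms. Assertion $(2)$ is stronger than the vanishing of scl: A.~Muranov \cite{Mur} constructed a group on which scl vanishes while cl is unbounded on a cyclic subgroup. Thus on $SL_3(\mathbb{C}[x])$ the commutator length is unbounded, but it is bounded along the powers of each element.

A countable group has Monod's \textit{property} (TT) if every quasi-cocycle with coefficients in a unitary representation is bounded. The first part of the next theorem answers Mimura's question on universal lattices.

\begin{thm}\label{thm:TT}
Let $A$ be a commutative ring.
\begin{itemize}
\item[$(1)$] If $A$ is finitely generated and $n\geq 3$, then $EL_n(A)$ has property $(\mathrm{TT})$. In particular, all universal lattices have it.
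\item[$(2)$] If $n\geq 5$, then $H^2_b(EL_n(A);\R)=0$.
\end{itemize}
\end{thm}

We derive these results from a uniform estimate on powers.

\begin{thm}\label{thm:power}
For all $n\geq 3$ and $L\geq 1$ there is a constant $N(n,L)$ with the following property. If $A$ is a commutative ring and $g\in EL_n(A)$ satisfies $\ell(g)\leq L$, then
$$
\ell(g^k)\leq N(n,L)\qquad\text{for all }k\in\Z.
$$
\end{thm}

The proof treats the sequence of all powers of a generic element as one matrix $\gamma$ over an infinite product of polynomial rings. Such products were used to study word length in \cite{Kal}. Modulo elementary matrices, $\tr\gamma$ is the inverse of $\gamma$, because $\gamma$ can be reduced to size two. On the other hand, $\gamma$ becomes conjugate to $\tr\gamma$ once a single monic polynomial is inverted. A theorem of A.~A.~Suslin then shows that $\gamma^2$ is a product of elementary matrices.

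It remains to ask whether Theorem~\ref{thm:main} holds for all associative rings. It does not, for any $n$.

\begin{thm}\label{thm:noncomm}
Let $B$ be the free associative ring $\Z\langle x_1,\ldots,x_m\rangle$ with $m\geq 2$. Then $\QH(EL_n(B))$ is infinite dimensional for every $n\geq 3$. The same conclusion holds for a suitable division ring $B$.
\end{thm}

Hence the noncommutative universal lattices, which have property (T) by M.~Ershov and A.~Jaikin-Zapirain \cite{EJ}, fail to have (TT). The closest earlier work on this side is that of P.~Gvozdevsky \cite{Gvo}, who bounded commutator lengths in $GL_n(D)$ from below in terms of those in $D^\times$. Proposition~\ref{prop:det} is a dual form of his idea, and we combine it with a computation for matrices over the free ring.

\section{\textbf{Preliminaries on quasi-homomorphisms and elementary linear groups}}\label{sec:pre}

A quasi-homomorphism $\phi$ is \textit{homogeneous} if $\phi(g^k)=k\phi(g)$ for all $g$ and all $k\in\Z$. The following facts are standard; see \cite[Chapter 2]{Cal} and \cite[Section 2]{Mim1}.

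\begin{lem}\label{lem:hom}
Every quasi-homomorphism $\psi$ is at bounded distance from the homogeneous quasi-homomorphism $\overline{\psi}(g)=\lim_{k\to\infty}\psi(g^k)/k$. A homogeneous quasi-homomorphism $\phi$ on $\Gamma$ has the following properties.
\begin{itemize}
\item[$(1)$] It is invariant under conjugation.
\item[$(2)$] Its restriction to any solvable subgroup is a homomorphism.
\item[$(3)$] If it vanishes on a normal subgroup $H$, then it factors through $\Gamma/H$.
\end{itemize}
\end{lem}

We write $[g,h]=ghg^{-1}h^{-1}$. For distinct indices $i,j,l$ one has
\begin{equation}\label{eq:comm}
[e_{il}(a),e_{lj}(b)]=e_{ij}(ab).
\end{equation}
In particular $EL_n(B)$ is perfect for $n\geq 3$, so $\QH(EL_n(B))$ is isomorphic to the space of homogeneous quasi-homomorphisms on this group.

We need three theorems of Suslin. Parts $(1)$ and $(2)$ below are \cite[Corollaries 1.4 and 5.7]{Sus}; for $(2)$ see also \cite[Lemma 3.3]{Sta2}. Part $(3)$ is a special case of \cite[Theorem III.3.3]{Lam}.

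\begin{thm}[Suslin]\label{thm:Suslin}
Let $A$ be any commutative ring and let $n\geq 3$.
\begin{itemize}
\item[$(1)$] The group $EL_n(A)$ is normal in $GL_n(A)$.
\item[$(2)$] If $q\in A[x]$ is monic, then $GL_n(A[x])\cap EL_n(A[x][1/q])=EL_n(A[x])$.
\item[$(3)$] Let $m\geq 1$, and let $\mathfrak{a}$ be an ideal of $\Z[x_1,\ldots,x_m]$ contained in no prime of height at most $1$. After a change of variables, $\mathfrak{a}$ contains a polynomial which is monic in the last variable.
\end{itemize}
\end{thm}

Suslin also proved that $SL_n=EL_n$ over $\Z[x_1,\ldots,x_m]$ for $n\geq 3$ \cite[Corollary 6.5]{Sus}.

We use \textit{prime avoidance} in its coset form. Suppose that $a\in A$, that $\mathfrak{a}$ is an ideal, and that none of finitely many given primes contains both $a$ and $\mathfrak{a}$. Then some element of $a+\mathfrak{a}$ lies outside all of these primes.

For a commutative ring $A$, the boldface letter $\mathbf{A}$ denotes the product ring $A^{\Z}$. It contains $A$ as the constant sequences. A matrix over $\mathbf{A}$ is a sequence of matrices over $A$.

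\begin{lem}\label{lem:product}
A sequence $(g_k)_{k\in\Z}$ in $EL_n(A)$ belongs to $EL_n(\mathbf{A})$ if and only if $\sup_k\ell(g_k)<\infty$.
\end{lem}

\begin{proof}
Necessity is clear. For sufficiency, list the $n(n-1)$ off-diagonal positions in a fixed order, and repeat this list $L$ times. By inserting factors $e_{ij}(0)$, every element of length at most $L$ can be written as a product of elementary matrices whose positions follow the resulting list. When this is done for all $g_k$, the factors in each place form an elementary matrix over $\mathbf{A}$.
\end{proof}

\section{\textbf{Proof of Theorem~\ref{thm:power}}}\label{sec:power}

Fix $n\geq 3$. The proof rests on three propositions.

The first is a weak form of Vaserstein's bounded reduction theorem \cite{Vas}. Since that paper is unpublished, we include a proof. It follows Suslin's solution of Serre's problem, as presented in \cite[Chapter III]{Lam}, and counts the steps.

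\begin{prop}\label{prop:reduce}
Let $P=\Z[x_1,\ldots,x_m]$. Then $SL_n(\bP)$ is generated by $EL_n(\bP)$ and $SL_2(\bP)$.
\end{prop}

\begin{proof}
By a \textit{move} we mean an element of $SL_2(P)$ acting on two of the coordinates of a column. Elementary matrices are moves.

\medskip
\textbf{Claim.} \textit{Let $r\geq 3$. Every unimodular column $v\in P^r$ can be taken to $\tr(0,\ldots,0,1)$ by a number of moves which is bounded in terms of $m$ and $r$.}
\medskip

We argue by induction on $m$. For $m=0$, it is enough to use $r-1$ moves. Let $m\geq 1$.

\textit{Step 1: we may assume that $v_1$ is monic.} After one move, $v_2\neq 0$. By prime avoidance and $r-2$ further moves, we arrange that no prime factor of $v_2$ divides $v_3$. By Theorem~\ref{thm:Suslin}(3), we can then write $P=A[x]$, with $A\cong\Z[x_1,\ldots,x_{m-1}]$, so that the ideal $(v_2,v_3)$ contains a polynomial $f$ monic in $x$. Adding $x^sf$ to $v_1$, for a large $s$, takes two moves and makes $v_1$ monic.

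\textit{Step 2: there are $c_0,\ldots,c_m\in A$ generating the unit ideal, and $w_0,\ldots,w_m\in v_2+(v_3,\ldots,v_r)$, such that $c_l\in(v_1,w_l)$.} Suppose $c_0,\ldots,c_{l-1}$ are chosen, and let $\mathfrak{p}_1,\ldots,\mathfrak{p}_t$ be the minimal primes of $A$ over the ideal they generate. Since $P/(v_1)$ is finite over $A$, only finitely many primes of $P$ contain $v_1$ and lie over some $\mathfrak{p}_i$. As $v$ is unimodular, we can choose $w_l\in v_2+(v_3,\ldots,v_r)$ outside all of them.

The ring $P/(v_1,w_l)$ is integral over its subring $A/(A\cap(v_1,w_l))$. By lying over, $A\cap(v_1,w_l)$ is contained in no $\mathfrak{p}_i$. Choose $c_l$ in this ideal and outside all $\mathfrak{p}_i$. By induction on $l$, a prime containing $c_0,\ldots,c_l$ has height at least $l+1$. Since $\dim A=m$, no prime contains $c_0,\ldots,c_m$.

\textit{Step 3: if $b,b'\in P$ are congruent modulo $c_l$, then at most $4r$ moves take $v(b)$ to $v(b')$.} Here $v(b)$ is the result of substituting $b$ for $x$. Put $c=c_l$ and $w=w_l$. We may assume $c\neq 0$. Write $c=f_1v_1+f_2w$.

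First use $r-2$ moves to replace $v_2(b)$ by $w(b)$. For $j\geq 3$, the difference $v_j(b')-v_j(b)$ is a multiple of $c=f_1(b)v_1(b)+f_2(b)w(b)$. So $2(r-2)$ moves replace each $v_j(b)$, $j\geq 3$, by $v_j(b')$. Now set
$$
W=\begin{pmatrix}v_1&-f_2\\ w&f_1\end{pmatrix},\qquad \det W=c.
$$
Modulo $c$ we have $W(b')\,\mathrm{adj}\,W(b)\equiv W(b)\,\mathrm{adj}\,W(b)\equiv 0$. Hence $W(b')W(b)^{-1}$ belongs to $SL_2(P)$. This move takes the first two entries to $v_1(b')$ and $w(b')$. Finally, $r-2$ moves replace $w(b')$ by $v_2(b')$.

\textit{Step 4.} Write $1=\sum_l a_lc_l$ with $a_l\in A$, and put $b_l=x(1-\sum_{i<l}a_ic_i)$. Then $b_0=x$, $b_{m+1}=0$, and $b_l\equiv b_{l+1}$ modulo $c_l$. By Step 3, at most $4r(m+1)$ moves take $v$ to the unimodular column $v(0)\in A^r$. The induction hypothesis completes the proof of Claim.

Apply Claim to the last column of an element of $SL_r(P)$, and then clear the last row by $r-1$ elementary column operations. This reduces the matrix to $SL_{r-1}(P)$. Doing so for $r=n,\ldots,3$, we see that each element of $SL_n(P)$ is a product of boundedly many moves. Every move is conjugate into the upper left $SL_2(P)$ by one of the finitely many signed permutation matrices in $EL_n(\Z)$. Inserting identity factors as in Lemma~\ref{lem:product}, we obtain the proposition.
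\end{proof}

The second proposition extends Theorem~\ref{thm:Suslin}(2) to sequences of polynomials of unbounded degree. The patching argument in its proof is a standard one which goes back to Suslin; compare \cite[Lemma 3.4]{Sta1}. Note that an element of $\bP[1/q]$ is a sequence of fractions whose denominator is \textit{one fixed} power of $q$.

\begin{prop}\label{prop:monic}
Let $A$ be a commutative ring, let $P=A[x]$, and let $q\in P$ be monic. Then
$$
SL_n(\bP)\cap EL_n(\bP[1/q])=EL_n(\bP).
$$
\end{prop}

\begin{proof}
Since $q$ is not a zero divisor in $\bP$, we have $\bP\subset\bP[1/q]$. Let $Q=\mathbf{A}[x]$, regarded as the subring of $\bP$ which consists of the sequences of bounded degree. Division with remainder by powers of $q$, and comparison of degrees, give
\begin{equation}\label{eq:patch}
\bP[1/q]=q^M\bP+Q[1/q]\quad\text{for all }M\geq 0,\qquad \bP\cap Q[1/q]=Q.
\end{equation}

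Let $E(M)$ be the group generated by all $e_{ij}(q^Mf)$ with $f\in\bP$. Consider $\epsilon=e_{ab}(p/q^s)$ with $p\in\bP$. If $(i,j)\neq(b,a)$, the commutator relations show that $\epsilon\, e_{ij}(q^{M+s}f)\,\epsilon^{-1}\in E(M)$. For the remaining position, choose $l\neq a,b$ and write
$$
e_{ba}(q^{2M+2s}f)=[e_{bl}(q^{M+s}f),e_{la}(q^{M+s})].
$$
It follows that $\epsilon E(2M+2s)\epsilon^{-1}\subset E(M)$. By iteration, for each $\beta\in EL_n(\bP[1/q])$ there is an $M$ with $\beta E(M)\beta^{-1}\subset EL_n(\bP)$.

We deduce that
\begin{equation}\label{eq:split}
EL_n(\bP[1/q])=EL_n(\bP)\cdot EL_n(Q[1/q]).
\end{equation}
It suffices to check that the right-hand side is stable under right multiplication by $e_{ij}(f)$ for $f\in\bP[1/q]$. Let $\alpha\in EL_n(\bP)$ and $\beta\in EL_n(Q[1/q])$, and choose $M$ for $\beta$ as above. By \eqref{eq:patch}, $f=q^Mf'+f''$ with $f'\in\bP$ and $f''\in Q[1/q]$. Then
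$$
\alpha\beta\, e_{ij}(f)=\bigl(\alpha\cdot\beta e_{ij}(q^Mf')\beta^{-1}\bigr)\cdot\bigl(\beta e_{ij}(f'')\bigr)
$$
has the required form.

Now let $\gamma\in SL_n(\bP)\cap EL_n(\bP[1/q])$, and write $\gamma=\alpha\beta$ as in \eqref{eq:split}. The entries of $\beta=\alpha^{-1}\gamma$ lie in $\bP\cap Q[1/q]=Q$. Thus $\beta\in SL_n(Q)\cap EL_n(Q[1/q])$. Theorem~\ref{thm:Suslin}(2), applied to the ring $\mathbf{A}$, gives $\beta\in EL_n(Q)$. Therefore $\gamma\in EL_n(\bP)$. The other inclusion is obvious.
\end{proof}

The third proposition constructs a generic element which is conjugate to its transpose after one monic polynomial is inverted.

\begin{prop}\label{prop:generic}
Let $L\geq 1$. There are a polynomial ring $A_0$ over $\Z$ in finitely many variables, a monic element $q$ of $P=A_0[x]$, and $g\in EL_n(P)$ with the following properties.
\begin{itemize}
\item[$(1)$] For every commutative ring $A$, each element of $EL_n(A)$ of elementary length at most $L$ is the image of $g$ under some ring homomorphism $P\to A$.
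\item[$(2)$] There is $z\in GE_n(P[1/q])$ such that $g=z\,\tr g\,z^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
Enlarge $L$ so that all signed permutation matrices in $SL_n(\Z)$ have length at most $L$. Let $(i_1,j_1),\ldots,(i_m,j_m)$ be the list of positions from the proof of Lemma~\ref{lem:product}. Put $P=\Z[y,x_1,\ldots,x_m]$ and
$$
g_0=e_{i_1j_1}(x_1)\cdots e_{i_mj_m}(x_m),\qquad h=\prod_{1\leq i\leq n/2}e_{n+1-i,\,i}(y^{n-i}),\qquad g=g_0h.
$$
Property $(1)$ holds, since we can send $y$ to $0$.

Let $\varepsilon_1,\ldots,\varepsilon_n$ be the standard basis of $P^n$, and let $(\varepsilon_J)_{|J|=r}$ be the associated basis of $\wedge^rP^n$. Put $S_r=\{1,\ldots,r\}$ and $T_r=\{n-r+1,\ldots,n\}$.

\textit{Step 1: every minor of $g_0$ is a non-zero polynomial with coefficients in $\{0,\pm1\}$.} We have $\wedge^re_{ij}(t)=1+tX_{ij}$, where $X_{ij}$ sends each basis vector to $0$ or, up to sign, to a basis vector. Products of the $X_{ij}$ have the same property. As the variables $x_l$ are distinct, the coefficient of each monomial in $\wedge^rg_0$ is such a product or zero. This proves the assertion on coefficients. Any given minor takes the value $\pm1$ at a suitable signed permutation matrix of determinant $1$, and that matrix is a specialization of $g_0$. So the minor is non-zero.

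\textit{Step 2: the leading term of $\wedge^rh$.} Let $1\leq r\leq n-1$, and put $r'=\min(r,n-r)$ and $d_r=\sum_{i=1}^{r'}(n-i)$. The vector $(\wedge^rh)\varepsilon_J$ is a sum over the subsets $\Sigma$ of
$$
\{i\leq n/2 : i\in J,\ n+1-i\notin J\}.
$$
The term corresponding to $\Sigma$ is $\pm y^{\sum_{i\in\Sigma}(n-i)}\varepsilon_{J'}$, where $J'$ is obtained from $J$ by replacing each $i\in\Sigma$ by $n+1-i$. Since $|\Sigma|\leq r'$, the exponent is at most $d_r$, with equality only for $\Sigma=\{1,\ldots,r'\}$. This $\Sigma$ occurs exactly when $J=S_r$, and then $J'=T_r$. Hence the entry of $\wedge^rh$ in row $T_r$ and column $S_r$ is $\pm y^{d_r}$, and all other entries have smaller degree.

\textit{Step 3: the choice of $q$.} Let $K$ be the matrix with columns $\varepsilon_1,g\varepsilon_1,\ldots,g^{n-1}\varepsilon_1$, and let $\omega_r$ be the wedge product of its first $r$ columns. The leading principal minor $\delta_r$ of $K$ is the $S_r$-coordinate of $\omega_r$, and
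\begin{equation}\label{eq:krylov}
\omega_1=\varepsilon_1,\qquad \omega_{r+1}=\varepsilon_1\wedge(\wedge^rg_0)(\wedge^rh)\,\omega_r.
\end{equation}
Let $\mu_r$ be the minor of $g_0$ with rows $\{2,\ldots,r+1\}$ and columns $T_r$. We show by induction that all coordinates of $\omega_r$ have degree at most $d_1+\cdots+d_{r-1}$ in $y$, and that the coefficient of this power of $y$ in $\delta_r$ is $\pm\mu_1\cdots\mu_{r-1}$.

This is clear for $r=1$. If it holds for $r$, then Step 2 and \eqref{eq:krylov} give the degree bound for $\omega_{r+1}$. They also show that the coefficient of $y^{d_1+\cdots+d_r}$ in $\omega_{r+1}$ is
$$
\pm\mu_1\cdots\mu_{r-1}\;\varepsilon_1\wedge(\wedge^rg_0)\varepsilon_{T_r}.
$$
The $S_{r+1}$-coordinate of this vector is $\pm\mu_1\cdots\mu_r$, as required.

Write $x_0=y$, and order monomials lexicographically with $x_0>x_1>\cdots>x_m$. By Step 1, each $\delta_r$ has leading coefficient $\pm1$. Choose the sign in $q=\pm\delta_1\cdots\delta_n$ so that $q$ has leading coefficient $1$. Take an integer $M$ greater than the total degree of $q$, and put
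$$
x=x_m,\qquad x_l'=x_l-x^{M^{m-l}}\quad(0\leq l<m),\qquad A_0=\Z[x_0',\ldots,x_{m-1}'].
$$
Then $P=A_0[x]$, and a monomial $\prod_lx_l^{a_l}$ is monic in $x$ of degree $\sum_la_lM^{m-l}$. These degrees order the monomials of $q$ lexicographically. So $q$ is monic in $x$.

\textit{Step 4: the choice of $z$.} All leading principal minors of $K$ are units in $P[1/q]$. By Gaussian elimination, $K$ and $\tr K$ lie in $GE_n(P[1/q])$. Let $\sum_{i=0}^nc_it^i$ be the characteristic polynomial of $g$, and put $c_i=0$ for $i>n$. By the Cayley--Hamilton theorem, $gK=KC$, where $C$ is the companion matrix:
$$
C\varepsilon_j=\varepsilon_{j+1}\quad(j<n),\qquad C\varepsilon_n=-\sum_{i=1}^nc_{i-1}\varepsilon_i.
$$
Let $H$ be the symmetric matrix $(c_{i+j-1})_{1\leq i,j\leq n}$. Reversing the order of its columns gives a unit upper triangular matrix, so $H\in GE_n(P)$. The matrix $CH$ has $(1,1)$-th entry $-c_0$, zeros elsewhere in its first row and column, and $(i,j)$-th entry $c_{i+j-2}$ for $i,j\geq2$. It is therefore symmetric, which means $CH=H\,\tr C$. For $z=KH\,\tr K$ we obtain
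$$
gz=KCH\,\tr K=KH\,\tr(KC)=KH\,\tr(gK)=z\,\tr g.
$$
This proves $(2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Take $P$, $q$, $g$ and $z$ from Proposition~\ref{prop:generic}. Ring homomorphisms do not increase elementary length. By property $(1)$, it is therefore enough to prove that $\sup_k\ell(g^k)<\infty$ for this one element $g$.

By Theorem~\ref{thm:Suslin}(1), we have a quotient homomorphism
$$
\pi\colon GL_n(\bP[1/q])\longrightarrow GL_n(\bP[1/q])/EL_n(\bP[1/q]).
$$
We regard $z$ as a constant sequence, and claim that
\begin{equation}\label{eq:three}
\pi(\tr\sigma^{-1})=\pi(\sigma)=\pi(z\sigma z^{-1})\qquad\text{for all }\sigma\in SL_n(\bP).
\end{equation}
All three expressions are homomorphisms in $\sigma$ which are trivial on $EL_n(\bP)$. By Proposition~\ref{prop:reduce}, we may thus assume $\sigma\in SL_2(\bP)$. Then $\tr\sigma^{-1}$ is the conjugate of $\sigma$ by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in EL_2(\Z)$, which gives the first equality. Since $z\in GE_n$, and since $\mathrm{diag}(u,u^{-1})\in EL_2$ for every unit $u$, we have $\pi(z)=\pi(\mathrm{diag}(1,\ldots,1,\det z))$. This diagonal matrix commutes with $\sigma$ because $n\geq 3$. The second equality follows.

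Now put $\gamma=(g^k)_{k\in\Z}\in SL_n(\bP)$. Property $(2)$ gives $\gamma=z\,\tr\gamma\,z^{-1}$. By \eqref{eq:three},
$$
\pi(\gamma)=\pi(\tr\gamma)=\pi(\gamma)^{-1}.
$$
Hence $\gamma^2\in EL_n(\bP[1/q])$, and Proposition~\ref{prop:monic} shows that $\gamma^2\in EL_n(\bP)$. By Lemma~\ref{lem:product}, the numbers $\ell(g^{2k})$ are bounded. So are the numbers $\ell(g^{2k+1})\leq\ell(g^{2k})+\ell(g)$.
\end{proof}

\section{\textbf{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:TT}}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with $(2)$. By \eqref{eq:comm}, $\mathrm{cl}\leq\ell$. More generally, if $\nu$ is a conjugation-invariant norm, then \eqref{eq:comm} gives $\nu(e_{ij}(a))\leq2\nu(e_{lj}(1))$ for $l\neq i,j$. So $\nu$ is at most a constant multiple of $\ell$, and Theorem~\ref{thm:power} applies.

For $(1)$, let $\phi$ be a homogeneous quasi-homomorphism on $EL_n(A)$. By Lemma~\ref{lem:hom}(1), $|\phi|\leq\Delta(\phi)$ on commutators. Hence for $k\geq 1$,
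$$
k|\phi(g)|=|\phi(g^k)|\leq 2\Delta(\phi)\,\mathrm{cl}(g^k).
$$
The right-hand side is bounded in $k$, so $\phi=0$. By Lemma~\ref{lem:hom}, every quasi-homomorphism on $EL_n(A)$ is bounded.

For $(3)$, let $\phi$ be a homogeneous quasi-homomorphism on $\Gamma$. By $(1)$ and Lemma~\ref{lem:hom}(3), it factors through $\Gamma/EL_n(A)$. Any two elements $g,h\in\Gamma$ lie in $GL_n(A')$ for some finitely generated subring $A'\subset A$. A theorem of A.~Bak \cite{Bak} states that $SL_n(A')/EL_n(A')$ is nilpotent whenever $n\geq3$ and $A'$ is a commutative noetherian ring of finite Krull dimension. Therefore $g$ and $h$ generate a solvable subgroup of $\Gamma/EL_n(A)$. By Lemma~\ref{lem:hom}(2), $\phi(gh)=\phi(g)+\phi(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TT}]
$(1)$ Property (TT) passes to quotients, so we may assume that $\Gamma=EL_n(A)$ is a universal lattice. Let $b\colon\Gamma\to\mathfrak{H}$ be a quasi-cocycle for a unitary representation. Write $b=b_0+b_1$ according to the decomposition of $\mathfrak{H}$ into the space of invariant vectors and its orthogonal complement.

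Mimura proved that for universal lattices with $n\geq3$, every quasi-cocycle into a unitary representation without non-zero invariant vectors is bounded. This is property (TT)/T; see \cite[Theorem 1.3]{Mim2}. So $b_1$ is bounded. For each $\xi\in\mathfrak{H}$, the real and imaginary parts of $\langle b_0(\cdot),\xi\rangle$ are quasi-homomorphisms. They are bounded by Theorem~\ref{thm:main}. The uniform boundedness principle shows that $b_0$ is bounded.

$(2)$ Let $n\geq 5$, and first let $P=\Z[x_1,\ldots,x_m]$. The Steinberg group $St_n(P)$ is the universal central extension of $EL_n(P)$ \cite{Kal2}, so $H_2(EL_n(P);\Z)$ is its kernel $K_{2,n}(P)$. By M.~S.~Tulenbaev \cite{Tul}, the map $K_{2,n}(A'[x_1,\ldots,x_m])\to K_2(A'[x_1,\ldots,x_m])$ is bijective if $A'$ is noetherian and $n\geq\max(5,\dim A'+3)$. Together with homotopy invariance of $K_2$ for regular rings, this gives
$$
H_2(EL_n(P);\Z)\cong K_2(P)\cong K_2(\Z)\cong\Z/2\Z.
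$$
Homology commutes with direct limits. So $H^2(EL_n(P);\R)=0$ for a polynomial ring $P$ over $\Z$ in any set of variables. By Theorem~\ref{thm:main} the comparison map is injective, and hence $H^2_b(EL_n(P);\R)=0$.

Finally, $A$ is a quotient of such a ring $P$. A surjection of groups induces an injection on $H^2_b(\,\cdot\,;\R)$, by a theorem of A.~Bouarich \cite{Bou}. This completes the proof.
\end{proof}

\section{\textbf{Proof of Theorem~\ref{thm:noncomm}}}\label{sec:noncomm}

Let $D$ be a division ring, and let $U\leq GL_n(D)$ be the group of unit upper triangular matrices. By the Bruhat decomposition, each $g\in GL_n(D)$ can be written as $g=u\,m(g)\,u'$, where $u,u'\in U$ and $m(g)$ is a uniquely determined monomial matrix. Given a homogeneous quasi-homomorphism $\psi$ on $D^\times$, we imitate the Dieudonn\'e determinant and define
$$
\Psi(g)=\sum_{a}\psi(a),
$$
where $a$ runs over the $n$ non-zero entries of $m(g)$.

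\begin{prop}\label{prop:det}
The function $\Psi$ is a quasi-homomorphism on $GL_n(D)$, and $\Delta(\Psi)\leq n^2\Delta(\psi)$.
\end{prop}

\begin{proof}
Put $\Delta=\Delta(\psi)$. The function $\Psi$ is invariant under multiplication by $U$ on either side. If $d$ is diagonal, then $m(gd)=m(g)d$, so
\begin{equation}\label{eq:diag}
|\Psi(gd)-\Psi(g)-\Psi(d)|\leq n\Delta.
\end{equation}

Let $s$ be the permutation matrix of the transposition $(i,i+1)$. We show that
\begin{equation}\label{eq:refl}
|\Psi(gs)-\Psi(g)|\leq2\Delta.
\end{equation}
Write $g=umu'$ and $u'=e_{i,i+1}(a)u''$, where the $(i,i+1)$-th entry of $u''\in U$ is zero. Then $su''s\in U$, so $\Psi(gs)=\Psi(m\,e_{i,i+1}(a)s)$. If $m\,e_{i,i+1}(a)m^{-1}\in U$, then $m(gs)=ms$ and $\Psi(gs)=\Psi(g)$.

Otherwise $a\neq0$ and $m\,e_{i+1,i}(a^{-1})m^{-1}\in U$. In the coordinates $i$ and $i+1$ we have
$$
e_{i,i+1}(a)s=\begin{pmatrix}a&1\\1&0\end{pmatrix}
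=\begin{pmatrix}1&0\\a^{-1}&1\end{pmatrix}
\begin{pmatrix}a&0\\0&-a^{-1}\end{pmatrix}
\begin{pmatrix}1&a^{-1}\\0&1\end{pmatrix}.
$$
So $m(gs)$ is obtained from $m$ by multiplying one entry by $a$ and another by $-a^{-1}$. Since $\psi(-a^{-1})=-\psi(a)$ by Lemma~\ref{lem:hom}(2), we get \eqref{eq:refl}.

Any $h\in GL_n(D)$ has the form $u\,d\,s_1\cdots s_t\,u'$, where $u,u'\in U$, the matrix $d$ is diagonal with $\Psi(d)=\Psi(h)$, and the $s_i$ are adjacent transpositions with $t\leq n(n-1)/2$. By \eqref{eq:diag} and \eqref{eq:refl},
$$
|\Psi(gh)-\Psi(g)-\Psi(h)|\leq n\Delta+n(n-1)\Delta=n^2\Delta.\qedhere
$$
\end{proof}

On the upper left $GL_2(D)$ there is a simple formula. If $g_{21}\neq0$, then $m(g)=\left(\begin{smallmatrix}0&b\\c&0\end{smallmatrix}\right)$ with $c=g_{21}$ and $b^{-1}=(g^{-1})_{21}$. Therefore
\begin{equation}\label{eq:two}
\Psi(g)=\psi(g_{21})-\psi\bigl((g^{-1})_{21}\bigr).
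\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:noncomm}]
Let $F$ be the free group on $x,y$, and let $\deg\colon F\to\Z$ be the homomorphism which sends both generators to $1$. Free groups are bi-orderable. Comparing degrees first, and breaking ties by any bi-invariant order, we get a bi-invariant order on $F$ in which elements of larger degree are larger.

Let $D$ be the Mal'cev--Neumann division ring \cite{Neu} of formal series $\sum_{w\in F}c_ww$ with rational coefficients, such that each non-empty subset of the support has a largest element. It contains $\Z\langle x,y\rangle$. The map $\lambda\colon D^\times\to F$ which takes a series to the largest element of its support is a homomorphism.

Let $f$ be a homogeneous quasi-homomorphism on $F$, and let $\Psi_f$ be the function associated with $\psi=f\circ\lambda$. For a word $w=a_1\cdots a_{2r}$ of even length in the letters $x,y$, let $w^*=a_{2r}\cdots a_1$ be its reversal, and put
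$$
g_w=e_{12}(a_1)e_{21}(a_2)\cdots e_{12}(a_{2r-1})e_{21}(a_{2r})\in EL_n(\Z\langle x,y\rangle).
$$
The only term of top degree in $(g_w)_{21}$ is $a_2\cdots a_{2r}$, and the only one in $(g_w^{-1})_{21}$ is $-a_{2r}\cdots a_2$. Since $g_w^k=g_{w^k}$ for $k\geq1$, formula \eqref{eq:two} gives
$$
\Psi_f(g_w^k)=f(a_1^{-1}w^k)-f((w^*)^ka_1^{-1}).
$$
Dividing by $k$ and passing to the limit, we obtain
\begin{equation}\label{eq:rev}
\overline{\Psi_f}(g_w)=f(w)-f(w^*).
\end{equation}

For $j\geq1$ put $w_j=xyx^2y^{2j}$. Let $f_j$ be the homogenization of Brooks' counting quasi-homomorphism for the word $w_jx$; see \cite[Section 2.3]{Cal}. For a positive word $w$, the value $f_j(w)$ is the number of occurrences of $w_jx$ per period in the periodic word $www\cdots$.

In the powers of $w_i$, the subword $xyx$ occurs only at the start of a period. So $f_j(w_i)$ is $1$ if $i=j$ and $0$ otherwise. In the powers of $w_i^*=y^{2i}x^2yx$, the subword $xyx^2$ does not occur. So $f_j(w_i^*)=0$. By \eqref{eq:rev}, $\overline{\Psi_{f_j}}(g_{w_i})$ is $1$ if $i=j$ and $0$ otherwise.

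Hence the homogeneous quasi-homomorphisms $\overline{\Psi_{f_j}}$ are linearly independent on $EL_n(\Z\langle x,y\rangle)$, and so also on $EL_n(D)$. For $m>2$ we pull them back along a surjection $\Z\langle x_1,\ldots,x_m\rangle\to\Z\langle x,y\rangle$. All these groups are perfect, and the theorem follows.
\end{proof}

\begin{rem}
The question in \cite[Subsection 2.2]{Mim2} also concerns the groups $Sp_{2r}(\Z[x_1,\ldots,x_m])$, $r\geq 2$. For $m\geq1$ the answer there is negative, by a standard construction. It suffices to treat $m=1$.

The universal cover of $Sp_{2r}(\R)$ carries a homogeneous quasi-homomorphism $\rho$ which, over $U(r)$, lifts the argument of the determinant \cite{BG}. For $g\in Sp_{2r}(\Z[x])$, choose a continuous lift $\widetilde g$ of the path $t\mapsto g(t)$, $0\leq t\leq1$, and put $\phi(g)=\rho(\widetilde g(1))-\rho(\widetilde g(0))$. By Lemma~\ref{lem:hom}(2) this does not depend on the lift, so $\phi$ is a homogeneous quasi-homomorphism.

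Take $g=\left(\begin{smallmatrix}x&-1\\1&0\end{smallmatrix}\right)$ acting on one symplectic plane. Then $g(t)$ is conjugate, continuously in $t$, to the rotation through $\arccos(t/2)$. Hence $|\phi(g)|=\pi/6$, and $\phi$ is unbounded. These groups have (TT)/T by \cite[Theorem 1.3]{Mim2}, so (TT)/T does not imply (TT).
\end{rem}

\begin{rem}
Two points are not settled here. Our argument gives no explicit value of $N(n,L)$, and we do not know whether it can be taken linear in $L$. For $n=3,4$, Theorem~\ref{thm:main} shows that $H^2_b(EL_n(A);\R)$ injects into $H^2(EL_n(A);\R)$, but we do not know whether it always vanishes.
\end{rem}

\end{document}
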